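\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^{n}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Cy}{\mathbf{C}}
\newcommand{\KB}{\mathcal{B}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Isotropic volume minimizers]{Regularity of Isotropic Volume Minimizers in Contact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a mass minimizing horizontal integral current, of any dimension, in a contact sub-Riemannian manifold is smooth on an open dense subset of its support. This solves a problem of Orriols, who treated Legendrian currents. We also prove that $C^{1}$ isotropic submanifolds which are stationary for volume under Hamiltonian or contact deformations are smooth. Both results rest on a regularity theory for a system that couples a double divergence equation to a second order system.
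\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the following statement: in a contact manifold of dimension $2n+1$, a mass minimizing horizontal integral current of any dimension $k\leq n$ is smooth on an open dense subset of its support. The Legendrian case $k=n$ is a theorem of Orriols \cite{Or}. He proved existence of minimizers for all $k$ and posed their regularity for $k<n$ as a problem, noting that no result seemed to be available even for graphs \cite[Section 1.1]{Or}. We treat both graphs and currents.

For graphs the problem is a system of mixed order. The unknown is a map
\[
v=(y,w,z):B_{1}\subset\R^{k}\rightarrow\R^{k}\times\R^{2(n-k)}\times\R .
\]
Put $f=(y,w)$ and let $\sigma$ be the standard symplectic form of $\R^{2(n-k)}$. We call $v\in C^{1}$ a weak solution if it satisfies the constraint
\begin{equation}\label{constraint}
z_{j}=y^{j}+\tfrac12\sigma(w,w_{j}),\qquad 1\leq j\leq k,
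\end{equation}
and the equation
\begin{equation}\label{main}
\int_{B_{1}}\left[A^{i}(x,v,Df)\cdot\psi_{i}+a(x,v,Df)\cdot\psi+b(x,v,Df)\chi\right]dx=0
\end{equation}
for all test functions of the form
\begin{equation}\label{test}
\psi=\big(D\eta+\sigma(Dh,w),\,h\big),\qquad\chi=\eta+\tfrac12\sigma(h,w),
\end{equation}
with $\eta\in C_{c}^{\infty}(B_{1})$ and $h\in C_{c}^{\infty}(B_{1};\R^{2(n-k)})$. Here $\sigma(Dh,w)$ is the vector with entries $\sigma(h_{j},w)$. The coefficients are smooth functions of $(x,v,P)$. We require the Legendre condition at the origin: for some $\lambda>0$,
\begin{equation}\label{elliptic}
\mathcal{A}(P,P)\geq\lambda|P|^{2},\qquad\text{where }\ \mathcal{A}(P,P')=\big(D_{P}A(0)P\big)\cdot P'.
\end{equation}

When $k=n$ there is no $w$, we have $y=Dz$, and \eqref{main} is a fourth order double divergence equation for $z$ of the type studied by Bhattacharya, Chen and Warren \cite{BCW}. When $k<n$ two new features appear. The constraint is nonlinear, so solutions of \eqref{constraint} cannot be subtracted or averaged. Also, the equation for $w$ should be of second order, but $\psi_{i}$ puts two derivatives on $h$.

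The system comes from the volume functional. A submanifold of a symplectic manifold is isotropic if the symplectic form vanishes on it, and a submanifold of a contact manifold $(M,\Xi)$ is horizontal if it is tangent to $\Xi$. Locally, the former lift to the latter. Critical points of volume under Hamiltonian deformations were introduced by Oh \cite{Oh} for Lagrangian submanifolds, and studied by Chen and Morvan \cite{CM} for smooth isotropic ones. Schoen and Wolfson \cite{SW} developed a regularity theory for minimizing Lagrangian maps of surfaces, and Qiu \cite{Qiu} extended it to isotropic maps of surfaces. These works use conformal parametrizations and a monotonicity formula. In higher dimensions that formula fails \cite[Appendix B]{Or}.

The regularity results known to us in higher dimensions all concern $k=n$. Chen and Warren \cite{CW} showed that $C^{1}$ Hamiltonian stationary Lagrangian submanifolds of $\mathbb{C}^{n}$ are analytic, and smoothness in symplectic manifolds was proved in \cite{BCW}. Partial regularity for Lipschitz gradient graphs is due to Bhattacharya and Skorobogatova \cite{BS} under a Hessian bound, and to Bhattacharya, Orriols and Skorobogatova \cite{BOS} when the Lagrangian angle is in $W^{1,2}$. Ding \cite{Ding} proved an Allard type theorem for Lagrangian currents with single-valued harmonic phase. These results, like that of \cite{Or}, use a scalar potential or the Lagrangian angle. Neither is available for $k<n$.

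Our starting point is the idea of \cite{BCW}: pass to a Darboux chart, keep the first variation in its weak double divergence form, and compare it with its constant coefficient linearization. We add two ingredients. First, we integrate the double divergence equation once. This produces an antisymmetric multiplier, which removes the second derivatives of $h$. The map $f$ and a potential for the multiplier then solve a strongly elliptic second order system. Second, we use two explicit families of contact maps, one which adds a smooth graph to a current and one which cuts a current off to a plane. They supply all the competitors in the proof of excess decay, so no Lipschitz approximation of the current is needed.

Our result for the system is as follows.

\begin{theorem}\label{T1}
Let $v\in C^{1}(B_{1})$ be a weak solution of \eqref{constraint}--\eqref{test} with $v(0)=0$ and $Df(0)=0$, and assume \eqref{elliptic}. Then $v$ is smooth near $0$. If $A,a,b$ are real analytic, so is $v$ near $0$.
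\end{theorem}

It has the following geometric consequence. The metrics are smooth, and no compatibility with the symplectic or contact structure is assumed.

\begin{theorem}\label{T2}
Let $L$ be a properly embedded $C^{1}$ submanifold of dimension $k$, $2\leq k\leq n$, of one of the following kinds:
\begin{enumerate}
\item $L$ is isotropic in a symplectic manifold $(M^{2n},\omega)$ with a Riemannian metric $g$, and its volume is stationary for compactly supported Hamiltonian flows;
\item $L$ is horizontal in a contact manifold $(M^{2n+1},\Xi)$ with a metric $g$ on $\Xi$, and its volume is stationary for compactly supported contact flows.
\end{enumerate}
Then $L$ is smooth. It is real analytic if the ambient structure is.
\end{theorem}

Following \cite{Or}, we call a current horizontal if it annihilates all forms $\theta\wedge\alpha+d\theta\wedge\alpha'$, where $\theta$ is a local contact form. For a rectifiable current this means that $\theta$ and $d\theta$ vanish on almost every tangent plane. A horizontal locally integral $k$-current $T$ is \emph{minimizing} in an open set $U$ if $\partial T=0$ in $U$, its mass in $U$ is finite, and
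\[
\|T\|_{g}(U)\leq\|T+X\|_{g}(U)
\]
for every horizontal integral $k$-cycle $X$ with compact support in $U$. It is \emph{locally minimizing} if it is minimizing near every point. A point of $\spt T$ is \emph{regular} if, near it, $T$ is an integer multiple of a smooth embedded oriented submanifold. The main theorem reads as follows.

\begin{theorem}\label{T3}
Let $(M^{2n+1},\Xi)$ be a contact manifold with a smooth metric $g$ on $\Xi$, and let $T$ be a locally minimizing horizontal $k$-current, $2\leq k\leq n$.
\begin{enumerate}
\item If the multiplicity of $T$ is at least $Q$ almost everywhere in an open set $U$, then $\|T\|_{g}$-almost every point of $U$ with multiplicity $Q$ is regular.
\item The regular points form an open dense subset of $\spt T$.
\item If $T$ has multiplicity one almost everywhere, the singular set has zero $k$-dimensional Hausdorff measure for the Carnot--Carath\'eodory distance.
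\end{enumerate}
The regular part is real analytic if $(M,\Xi,g)$ is.
\end{theorem}

There are no nonzero horizontal rectifiable currents with $k>n$, and $k=1$ is the classical case of geodesics. Together with the existence theorems of \cite[Section 3]{Or}, which hold for all $k\leq n$, we obtain:

\begin{corollary}
Let $2\leq k\leq n$. Every compactly supported horizontal integral $(k-1)$-cycle $R$ in the Heisenberg group $\Hn$ bounds a horizontal integral current $T$ of least mass, and any such $T$ is real analytic on an open dense subset of $\spt T\setminus\spt R$. In a closed contact manifold, every class in $H_{k}(M;\mathbb{Z})$ contains a horizontal cycle of least mass, and any such cycle is smooth on an open dense subset of its support.
\end{corollary}

Minimal submanifolds of $\R^{n}\subset\mathbb{C}^{n}$ are isotropic and stationary. So Theorem \ref{T2} contains Morrey's theorem on $C^{1}$ minimal submanifolds of $\R^{n}$ \cite{MorreyBook} as well as the geometric theorem of \cite{BCW}, and the cone of Lawson and Osserman \cite{LO} shows that $C^{1}$ cannot in general be weakened to Lipschitz. Likewise, area minimizing currents in $\R^{n}$ are horizontal minimizers in $\Hn$, so singularities occur in Theorem \ref{T3}. That theorem is the counterpart of Almgren's theorem for elliptic integrands \cite{Alm}. As there and in \cite{Or}, we do not estimate the measure of the singular set for arbitrary multiplicities.

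Several classical devices are used below. The multiplier plays the role of the pressure in incompressible problems. The hole filling argument follows Evans \cite{Ev}, and the $BV$ estimate for slices is that of Ambrosio and Kirchheim \cite{AK}, after Jerrard and Soner. Working at points of least multiplicity goes back to \cite{Alm} and \cite[5.3]{Fed}. As in \cite{Or}, the lower density bound comes from the isoperimetric inequality of Basso, Wenger and Young \cite{BWY}.

Section \ref{sec_pde} develops the theory of the system and proves Theorem \ref{T1}. In Section \ref{sec_EL} we introduce the contact maps, derive the Euler--Lagrange equations and prove Theorem \ref{T2}. Section \ref{sec_eps} contains an $\varepsilon$-regularity theorem for currents, from which Theorem \ref{T3} is deduced in Section \ref{sec_main}.

\bigskip

\textbf{Notations.} $B_{r}(x)$ is a ball in $\R^{k}$ and $B_{r}=B_{r}(0)$. Lower indices $i,j$ on functions of $x$ denote derivatives, and repeated indices are summed. The average of $q$ over a ball of radius $r$ is $(q)_{r}$. Throughout, $2\leq k\leq n$.

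\section{Elliptic theory of mixed order}\label{sec_pde}

\subsection{Preliminaries}

We first record four standard results.

\begin{theorem}[{\cite[Section 5.2]{GM}}]\label{const}
Let $\mathcal{C}$ be a constant bilinear form with $\mathcal{C}(Z,Z)\geq c|Z|^{2}$, $c>0$. Suppose $V\in W^{1,2}(B_{r})$ satisfies $\int\mathcal{C}(DV,DW)=0$ for all $W\in W_{0}^{1,2}(B_{r})$. Then for $\rho\leq r$
\[
\int_{B_{\rho}}|DV-(DV)_{\rho}|^{2}\leq C\left(\frac{\rho}{r}\right)^{k+2}\int_{B_{r}}|DV-(DV)_{r}|^{2}.
\]
\end{theorem}

\begin{lemma}[{\cite[Lemma 3.4]{HL}}]\label{HanLin}
Let $I\geq0$ be nondecreasing and suppose that
\[
I(\rho)\leq K\big[(\rho/r)^{k+2}+\varepsilon\big]I(r)+K'r^{k+1}\qquad\text{for }0<\rho\leq r\leq R.
\]
If $\varepsilon\leq\varepsilon^{\ast}(K,k)$, then $I(\rho)\leq C(K,k)\big(R^{-k-1}I(R)+K'\big)\rho^{k+1}$ for $\rho\leq R$.
\end{lemma}

\begin{lemma}[{\cite[Lemma 6.1]{Gi}}]\label{hole}
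Let $I\geq0$ be bounded on $[\rho,2\rho]$, let $0\leq t<1$, and suppose that
\[
I(r)\leq tI(s)+K(s-r)^{-2}+K'(s-r)^{-4}\qquad\text{for }\rho\leq r<s\leq2\rho.
\]
Then $I(\rho)\leq C(t)(K\rho^{-2}+K'\rho^{-4})$.
\end{lemma}

\begin{theorem}\label{morrey}
Let $U\in C^{1,\alpha}$ be a weak solution near $0$ of a system
\[
\partial_{i}\,\mathcal{G}^{i}(x,U,DU)=\mathcal{H}(x,U,DU)
\]
with smooth coefficients and as many equations as unknowns. Suppose that the derivative of $\mathcal{G}$ in the gradient variable satisfies the Legendre condition at $(0,U(0),DU(0))$. Then $U$ is smooth near $0$, and analytic there if $\mathcal{G},\mathcal{H}$ are.
\end{theorem}

Here smoothness follows by applying the Schauder estimates \cite[Section 5.4]{GM} to difference quotients, and analyticity is proved in \cite{Mo58}. In Section \ref{sec_eps} we will also need the linearization of \eqref{constraint}--\eqref{test}.

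\begin{lemma}\label{linear}
Let $\mathcal{A}$ be a constant bilinear form with $\mathcal{A}(P,P)\geq\lambda|P|^{2}$. Suppose that $u\in W^{2,2}(B_{1})$ and $w\in W^{1,2}(B_{1})$ satisfy
\begin{equation}\label{lineq}
\int_{B_{1}}\mathcal{A}\big((D^{2}u,Dw),(D^{2}\eta,Dh)\big)\,dx=0\qquad\forall\,\eta,h\in C_{c}^{\infty}(B_{1}).
\end{equation}
Then $u,w$ are smooth and $\|(u,w)\|_{C^{3}(B_{1/2})}\leq C(n,\lambda,|\mathcal{A}|)\,\|(u,Du,w)\|_{L^{2}(B_{1})}$.
\end{lemma}

\begin{proof}
For a cutoff function $\zeta$, take $\eta=\zeta^{4}u$ and $h=\zeta^{4}w$. Then
\[
(D^{2}\eta,Dh)=\zeta^{4}(D^{2}u,Dw)+O\big(\zeta^{2}|(u,Du,w)|\big),
\]
so $\|\zeta^{2}(D^{2}u,Dw)\|_{L^{2}}\leq C\|(u,Du,w)\|_{L^{2}(\spt\zeta)}$. Thus $(u,Du,w)$ gains one derivative in the interior. Derivatives of mollifications of $(u,w)$ solve the same system, so the estimate can be iterated. The Sobolev embedding finishes the proof.
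\end{proof}

\subsection{Main regularity results}

In the rest of this section $v$ is as in Theorem \ref{T1}. We split the coefficients according to $f=(y,w)$:
\[
A^{i}=\big((A^{ij})_{j\leq k},\hat{A}^{i}\big),\qquad a=\big((a^{j})_{j\leq k},\hat{a}\big).
\]
Evaluated along $v$, they are continuous functions of $x$. The first result turns \eqref{main} into a second order system, and the second improves $C^{1}$ to $C^{1,1/2}$.

\begin{proposition}\label{mult}
There are $\gamma\in C^{1,1/2}(\overline{B}_{1/2})$ and $\mu\in W^{1,2}(B_{1/2};\R^{k})$ with
\begin{equation}\label{gm}
\Delta\gamma=-b,\qquad\Delta\mu^{j}=a^{j}+\gamma_{j}-\partial_{i}A^{ij},\qquad\operatorname{div}\mu=0.
\end{equation}
For any such pair put $U=(y,w,\mu)$ and $\beta^{ij}=\mu^{j}_{i}-\mu^{i}_{j}$. Then
\begin{equation}\label{system}
\int\Big[\mathcal{C}(DU,DW)+\mathcal{R}(x,v,Df)\cdot DW-\beta^{ij}\sigma(h_{j},w_{i})+\mathcal{S}(x,v,Df,D\gamma)\cdot W\Big]dx=0
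\end{equation}
for all $W=(\phi,h,\nu)\in W_{0}^{1,2}(B_{1/2})$. Here $\mathcal{C}$ is a constant form as in Theorem \ref{const}. The functions $\mathcal{R},\mathcal{S}$ are smooth, analytic if $A,a,b$ are, and $D_{P}\mathcal{R}(0)=0$.
\end{proposition}

\begin{proposition}\label{holder}
The map $U$ is of class $C^{1,1/2}$ near $0$.
\end{proposition}

\subsection{Proof of Proposition \ref{mult}}

Let $\gamma$ be the Newtonian potential solving $\Delta\gamma=-b$ in $B_{3/4}$. It is $C^{1,1/2}$ because $b$ is bounded there. Equation \eqref{main} with $h=0$ reads
\[
\int\left[A^{ij}\eta_{ij}+(a^{j}+\gamma_{j})\eta_{j}\right]dx=0.
\]
In other words, $K^{j}=a^{j}+\gamma_{j}-\partial_{i}A^{ij}\in W^{-1,2}(B_{3/4})$ is divergence free. Solve $\Delta\tilde{\mu}=K$ with $\tilde{\mu}\in W_{0}^{1,2}(B_{3/4})$. Then $H=\operatorname{div}\tilde{\mu}$ is harmonic. Writing $x=(x^{1},x')$, set
\[
q(x)=\int_{0}^{x^{1}}H(t,x')\,dt+\tilde q(x'),\qquad\text{where }\ \Delta_{x'}\tilde q=-\partial_{1}H(0,x').
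\]
This function is harmonic near $\overline{B}_{1/2}$ and $\partial_{1}q=H$. So $\mu=\tilde{\mu}-(q,0,\dots,0)$ satisfies \eqref{gm}.

Now let $(\gamma,\mu)$ be any solution of \eqref{gm}. Since $\partial_{i}\beta^{ij}=\Delta\mu^{j}$, we have for all $\phi,\nu\in C_{c}^{1}(B_{1/2};\R^{k})$
\begin{align}
\int\left[(A^{ij}+\beta^{ij})\phi^{j}_{i}+(a^{j}+\gamma_{j})\phi^{j}\right]dx&=0,\label{m1}\\
\int\left[(A^{ij}+\mu^{j}_{i})\nu^{j}_{i}+(a^{j}+\gamma_{j})\nu^{j}\right]dx&=0.\label{m2}
\end{align}
Take $\phi^{j}=\sigma(h_{j},w)$ in \eqref{m1}. The antisymmetry of $\beta$ gives $\beta^{ij}\phi^{j}_{i}=\beta^{ij}\sigma(h_{j},w_{i})$. Subtract the result from \eqref{main} with $\eta=0$, and use $\int\gamma_{j}\,\partial_{j}\sigma(h,w)=\int b\,\sigma(h,w)$. We obtain
\begin{equation}\label{m3}
\int\left[\hat{A}^{j}\cdot h_{j}-\beta^{ij}\sigma(h_{j},w_{i})+\hat{a}\cdot h+\gamma_{j}\sigma(h,w_{j})-\tfrac12b\,\sigma(h,w)\right]dx=0,
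\end{equation}
in which $D^{2}h$ no longer appears. Finally, the distributional curl of \eqref{constraint}, computed by smoothing $w$, is
\begin{equation}\label{curl}
y^{j}_{i}-y^{i}_{j}+\sigma(w_{i},w_{j})=0.
\end{equation}

Let $\tau=\lambda/|\mathcal{A}|^{2}$. Add \eqref{m1}, \eqref{m3} and $\tau$ times \eqref{m2}, and subtract the integral of \eqref{curl} against $\nu^{j}_{i}$. The result is \eqref{system}, with
\begin{align*}
\mathcal{C}(DU,DW)&=\mathcal{A}\big(Df,(D\phi+\tau D\nu,Dh)\big)+\tau D\mu\cdot D\nu\\
&\qquad+(\mu^{j}_{i}-\mu^{i}_{j})\phi^{j}_{i}-(y^{j}_{i}-y^{i}_{j})\nu^{j}_{i},\\
\mathcal{R}\cdot DW&=\big(A-D_{P}A(0)Df\big)\cdot(D\phi+\tau D\nu,Dh)-\sigma(w_{i},w_{j})\nu^{j}_{i},
\end{align*}
and with $\mathcal{S}\cdot W$ collecting the terms free of derivatives of $W$. The identity extends to $W\in W_{0}^{1,2}$ by density, and clearly $D_{P}\mathcal{R}(0)=0$. On the diagonal the last two terms of $\mathcal{C}$ cancel. Hence, for $Z=(P,N)$ with $N$ in the slot of $D\mu$,
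\[
\mathcal{C}(Z,Z)\geq\lambda|P|^{2}-\tau|\mathcal{A}||P||N|+\tau|N|^{2}\geq\frac{\lambda}{2}|P|^{2}+\frac{\tau}{2}|N|^{2}.
\]
\hfill$\square$

\subsection{Proof of Proposition \ref{holder}}

Let $R<1/4$, $x_{0}\in B_{R}$ and $r\leq R$. All balls in this proof are centered at $x_{0}$. Set
\[
I(r)=\int_{B_{r}(x_{0})}|DU-(DU)_{r}|^{2},
\]
a nondecreasing function of $r$. By the Lax--Milgram theorem we can write $U=V+W$, where $V$ solves the system of Theorem \ref{const} and $W=(\phi,h,\nu)\in W_{0}^{1,2}(B_{r}(x_{0}))$. Then $\int\mathcal{C}(DU,DW)=\int\mathcal{C}(DW,DW)$. We use $W$ in \eqref{system}.

Constants may be subtracted from $\mathcal{R}$. Since $v\in C^{1}$, $v(0)=0$, $Df(0)=0$ and $D_{P}\mathcal{R}(0)=0$, there is $\varepsilon_{R}$, tending to $0$ with $R$, such that $|Df|\leq\varepsilon_{R}$ and
\[
\big|\mathcal{R}(x,v,Df)-\mathcal{R}(x_{0},v(x_{0}),(Df)_{r})\big|\leq\varepsilon_{R}|Df-(Df)_{r}|+Cr
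\]
on $B_{r}(x_{0})$. We do not yet know that $\beta$ is bounded. However, constants may be subtracted from $\beta$ too: if $\bar{\beta}$ is constant and antisymmetric, then
\[
\int\bar{\beta}^{ij}\sigma(h_{j},w_{i})=-\int\bar{\beta}^{ij}\sigma(h_{ij},w)=0
\]
for $h\in C_{c}^{\infty}$, so the left side vanishes for $h\in W_{0}^{1,2}$. Taking $\bar{\beta}=(\beta)_{r}$ gives
\[
\Big|\int\beta^{ij}\sigma(h_{j},w_{i})\Big|\leq C\varepsilon_{R}I(r)^{1/2}\|DW\|_{L^{2}}.
\]
The function $\mathcal{S}$ is bounded, so its term is at most $Cr^{(k+2)/2}\|DW\|_{L^{2}}$ by the Poincar\'e inequality. Altogether
\[
\int_{B_{r}(x_{0})}|DW|^{2}\leq C\varepsilon_{R}^{2}I(r)+Cr^{k+2}.
\]
With Theorem \ref{const} this yields, for $\rho\leq r\leq R$,
\[
I(\rho)\leq C\big[(\rho/r)^{k+2}+\varepsilon_{R}^{2}\big]I(r)+Cr^{k+2},
\]
where $C$ is independent of $R$ and $x_{0}$. Fix $R$ so small that Lemma \ref{HanLin} applies. Then $I(\rho)\leq C\rho^{k+1}$ uniformly in $x_{0}$, and Campanato's criterion gives $DU\in C^{1/2}$ near $0$. \hfill$\square$

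\subsection{Proof of Theorem \ref{T1}}

By Proposition \ref{holder}, the matrix $D\mu(0)$ is defined, and it is trace free. Replacing $\mu$ by $\mu-D\mu(0)x$ preserves \eqref{gm}, so we may assume $\beta(0)=0$. By \eqref{constraint}, $z$ is also $C^{1,1/2}$ near $0$. We adjoin to \eqref{system} the equations
\[
\partial_{j}\big(z_{j}-y^{j}-\tfrac12\sigma(w,w_{j})\big)=0,\qquad\partial_{j}\gamma_{j}=-b(x,v,Df).
\]
This is a determined system in divergence form for $(y,w,\mu,z,\gamma)\in C^{1,1/2}$. The quantities $w$, $Dw$, $\beta$ and $D_{P}\mathcal{R}$ vanish at the origin. Hence the principal part of the linearization there is the direct sum of $\mathcal{C}$ and two Laplacians, and Theorem \ref{morrey} applies. \hfill$\square$

\section{Derivation of the Euler--Lagrange equations in a Darboux chart}\label{sec_EL}

We write points of $\Hn=\R^{2n+1}$ as $p=(x,v)=(x,y,w,z)$ and put $\pi(p)=x$. Let
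\[
\theta=dz-y\cdot dx-\tfrac12\sigma(w,dw),\qquad\omega_{0}=d\theta=dx^{i}\wedge dy^{i}-\sigma .
\]
The form $\theta$ is left invariant for the product
\[
(x,y,w,z)(x',y',w',z')=\big(x+x',\,y+y',\,w+w',\,z+z'+y\cdot x'+\tfrac12\sigma(w,w')\big).
\]
The dilations are $\delta_{r}(x,f,z)=(rx,rf,r^{2}z)$. The gauge $\big(|(x,f)|^{4}+16(z-\frac12x\cdot y)^{2}\big)^{1/4}$ is smooth away from $0$, and its horizontal gradient has length at most one. It defines a left invariant distance equivalent to the Carnot--Carath\'eodory distance \cite[Section 2.1]{Or}. We denote its balls by $\KB_{r}(p)$.

A linear symplectic map of $(\R^{2n},\omega_{0})$ lifts to an automorphism of $\Hn$ which preserves $\theta$ and $z-\frac12x\cdot y$. Such maps act transitively on oriented isotropic $k$-planes. So by Darboux's theorem, given a point of a contact manifold and an oriented isotropic $k$-plane in $\Xi$ at that point, there is a chart in which $\Xi=\ker\theta$, the point is $0$, and the plane is the $x$-plane $\R^{k}$, oriented by $e=e_{1}\wedge\dots\wedge e_{k}$. The same holds for symplectic manifolds with $\omega_{0}$. The chart is analytic when the structure is.

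We identify $\ker\theta_{p}$ with $\R^{2n}$ by dropping the $z$-component. A metric on $\ker\theta$ is then a field $G(p)$ of positive matrices, and the standard metric is $G=I$. If $\Phi^{\ast}\theta$ is a multiple of $\theta$, we write $L_{\Phi}(p):\R^{2n}\rightarrow\R^{2n}$ for the restriction of $D\Phi(p)$ to $\ker\theta_{p}$.

\begin{definition}
For smooth functions $\eta(x),\varphi(x)\in\R$ and $h(x)\in\R^{2(n-k)}$, define the \textbf{shear} and the \textbf{cutoff}
\begin{align*}
\Phi_{\eta,h}(p)&=\big(x,\ y+D\eta+\sigma(Dh,w+\tfrac12h),\ w+h,\ z+\eta+\tfrac12\sigma(h,w)\big),\\
\Psi_{\varphi}(p)&=\big(x,\ \varphi^{2}y+zD(\varphi^{2}),\ \varphi w,\ \varphi^{2}z\big).
\end{align*}
A shear is \textbf{polynomial} if $\eta$ and $h$ are polynomials of degree at most $2$ and $1$. Its \textbf{size} is the largest absolute value of their coefficients.
\end{definition}

Both maps preserve $x$. Direct substitution gives
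\begin{equation}\label{contact}
\Phi_{\eta,h}^{\ast}\theta=\theta,\qquad\Psi_{\varphi}^{\ast}\theta=\varphi^{2}\theta,
\end{equation}
\begin{equation}\label{compose}
\Phi_{\eta,h}\circ\Phi_{\eta',h'}=\Phi_{\eta+\eta'+\frac12\sigma(h,h'),\,h+h'},\qquad
\delta_{r}\circ\Phi_{\eta,h}\circ\delta_{1/r}=\Phi_{r^{2}\eta(\cdot/r),\,rh(\cdot/r)}.
\end{equation}
By \eqref{contact}, both maps preserve the ideal generated by $\theta$ and $d\theta$, so they push horizontal currents to horizontal currents. A polynomial shear $\Phi$ covers an affine symplectic map of $\R^{2n}$. Hence $L_{\Phi}$ is constant, and $\Phi$ is the lift of $L_{\Phi}$ followed by a left translation. In particular, $\Phi$ distorts the gauge distance by a factor of at most $\max|L_{\Phi}^{\pm1}|$.

For a constant positive matrix $G$ and $\xi\in\bigwedge_{k}\R^{2n}$ put
\[
\ell_{G}(\xi)=\langle\xi,e\rangle_{G}/|e|_{G},\qquad F_{G}(\xi)=|\xi|_{G}-\ell_{G}(\xi).
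\]
For a linear map $P$ from the $x$-plane to the $f$-space put
\[
\xi(P)=(e_{1}+Pe_{1})\wedge\dots\wedge(e_{k}+Pe_{k})=e+\widehat{P}+O(|P|^{2}),
\]
where $\widehat{P}$ is the part linear in $P$.

\begin{lemma}\label{ellip}
Let $\Lambda^{-1}\leq G\leq\Lambda$. Then $F_{G}(e)=0$, $DF_{G}(e)=0$ and $D^{2}F_{G}(e)[e,\cdot\,]=0$. With positive constants depending on $n,\Lambda$,
\begin{gather*}
F_{G}(\xi)\leq C|\xi-e|^{2}\ \text{ for all }\xi,\qquad F_{G}(\xi)\geq c|\xi-e|^{2}\ \text{ for }|\xi|=1,\\
\mathcal{A}_{G}(P,P)\geq c|P|^{2},\qquad\text{where }\ \mathcal{A}_{G}(P,P')=D^{2}F_{G}(e)[\widehat{P},\widehat{P'}].
\end{gather*}
\end{lemma}

\begin{proof}
The function $F_{G}$ is $1$-homogeneous, smooth away from $0$, and
\[
F_{G}(\xi)=\tfrac12|\xi|_{G}\,\Big|\frac{\xi}{|\xi|_{G}}-\frac{e}{|e|_{G}}\Big|_{G}^{2}.
\]
This gives the identities and the upper bound. The lower bound follows because radial projection between the two unit spheres is bi-Lipschitz. Finally, $\mathcal{A}_{G}(P,P)=\operatorname{dist}_{G}(\widehat{P},\R e)^{2}/|e|_{G}$, while $\widehat{P}\perp e$ and $|\widehat{P}|=|P|$ in the standard metric.
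\end{proof}

\begin{lemma}\label{EL}
Let $G$ be a smooth metric on $\ker\theta$. Suppose that $v\in C^{1}$ has a horizontal graph whose volume is stationary for $\Phi_{t\eta,th}$ at $t=0$, for all $\eta,h\in C_{c}^{\infty}$. Then $v$ solves a system \eqref{constraint}--\eqref{test} which satisfies \eqref{elliptic}. Its coefficients are analytic if $G$ is.
\end{lemma}

\begin{proof}
Horizontality is \eqref{constraint}. The shear takes the graph of $v$ to the graph of
\[
v+t(\psi,\chi)+t^{2}\big(\tfrac12\sigma(Dh,h),0,0\big),
\]
with $\psi,\chi$ as in \eqref{test}. The volume of a graph is $\int|\xi(Df)|_{G(x,v)}dx$. The function $\ell_{G(0)}(\xi(P))$ is a combination of minors of $P$, so its integral is unchanged by compactly supported variations. Hence the first variation of volume is that of the integrand
\[
\mathcal{F}(x,v,P)=|\xi(P)|_{G(x,v)}-\ell_{G(0)}(\xi(P)).
\]
This gives \eqref{main} with $A=D_{P}\mathcal{F}$, $a=D_{f}\mathcal{F}$ and $b=\partial_{z}\mathcal{F}$. Since $\mathcal{F}(0,0,P)=F_{G(0)}(\xi(P))$ and $DF_{G(0)}(e)=0$, we have $\mathcal{A}=\mathcal{A}_{G(0)}$. Lemma \ref{ellip} gives \eqref{elliptic}.
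\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
In case (2), $d\theta$ vanishes on $L$, because pullback by a $C^{1}$ map commutes with $d$ on smooth forms in the sense of distributions. So in both cases we can choose a chart as above, centered at a given point of $L$ and adapted to its tangent plane. After a dilation, $L$ is near that point the graph over $B_{1}$ of a $C^{1}$ map $f$, or $v=(f,z)$, which vanishes to first order at $0$.

In case (1), the continuous $1$-form $y\cdot dx+\frac12\sigma(w,dw)$ on $B_{1}$ is closed because $L$ is isotropic. Let $z\in C^{1}$ be its primitive with $z(0)=0$, and regard $g$ as a matrix field independent of $z$. Then the graph of $v=(f,z)$ is horizontal and has the same volume as the graph of $f$.

The flow $\Phi_{t\eta,th}$ has contact Hamiltonian $\eta(x)+\sigma(h(x),w)$, and it covers the Hamiltonian flow of the same function on $\R^{2n}$. Multiply this function by a cutoff in the fiber variables that equals one near the graph. We get a compactly supported flow which moves the graph in the same way for small $t$. So Lemma \ref{EL} applies, and Theorem \ref{T1} completes the proof.
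\end{proof}

\section{An $\varepsilon$-regularity theorem for horizontal currents}\label{sec_eps}

\subsection{Preliminaries}

We use the basic theory of currents from \cite{Fed,Si}. For a horizontal rectifiable current $T$ in $\Hn$, the mass $\M(T)$, the measure $\|T\|$ and the unit tangent $\vec{T}\in\bigwedge_{k}\R^{2n}$ refer to the standard metric. The mass for a metric $G$ is $\M_{G}(T)=\int|\vec{T}|_{G}\,d\|T\|$. We need one result from metric geometry.

\begin{theorem}\label{iso}
Let $2\leq k\leq n$. Every compactly supported horizontal integral $(k-1)$-cycle $R$ in $\Hn$ has a filling $S$ of least mass among compactly supported horizontal integral currents, and $\M(S)\leq C(n)\M(R)^{k/(k-1)}$.
\end{theorem}

The inequality is \cite[Corollary 1.2]{BWY}, applied to $\Hn$ as explained there; fillings can be taken with bounded support by \cite[Lemma 3.4]{We}. For the translation from metric currents and for the existence of $S$, see \cite[Appendix A and Section 3]{Or}.

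\begin{lemma}\label{density}
Let $T$ be minimizing in $U\subset\Hn$ for a metric with $\Lambda^{-1}\leq G\leq\Lambda$. If $p\in\spt T$ and $\KB_{2r}(p)\subset U$, then $\|T\|(\KB_{r}(p))\geq c(n,\Lambda)r^{k}$.
\end{lemma}

\begin{proof}
Let $m(s)=\|T\|(\KB_{s}(p))>0$. For almost every $s<r$, the slice $\partial(T\res\KB_{s}(p))$ is a horizontal integral cycle of mass at most $m'(s)$. Let $S_{s}$ be its filling from Theorem \ref{iso}. Whenever $X=S_{s}-T\res\KB_{s}(p)$ is an allowed variation, we get
\begin{equation}\label{ode}
m(s)\leq Cm'(s)^{k/(k-1)},\qquad\text{that is,}\qquad(m^{1/k})'(s)\geq c.
\end{equation}

First apply this with $T$ replaced by a least mass filling $S$ of a cycle $R$, for which there is no restriction on $\spt X$. Integrating gives $\M(S)\geq c\operatorname{dist}(p,\spt R)^{k}$ for $p\in\spt S$. So $\spt S$ lies within distance $C\M(R)^{1/(k-1)}$ of $\spt R$.

We return to $T$. For almost every $s<r$, either $\spt S_{s}\subset U$ and \eqref{ode} holds, or $m'(s)\geq cr^{k-1}$ by the previous paragraph. One of the alternatives holds on a set of measure at least $r/2$. Integrating over that set gives $m(r)\geq cr^{k}$.
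\end{proof}

Let $\Cy_{r}=\pi^{-1}(B_{r})$. For a horizontal integer rectifiable $k$-current $T$ of finite mass in $\Cy_{1}$, define the excess
\[
\E(T,r)=r^{-k}\int_{\Cy_{r}}\left(|\vec{T}-e|^{2}+\frac{|f|^{2}}{r^{2}}+\frac{z^{2}}{r^{4}}\right)d\|T\|.
\]
Here $f,z,v$ denote coordinate functions. Note that $\E(T,r)=\E((\delta_{1/r})_{\#}T,1)$.

\begin{definition}
Let $Q\in\mathbb{N}$, $\Lambda\geq1$ and $\kappa\geq0$. Such a current $T$ is \textbf{$(Q,\Lambda,\kappa)$-admissible} if:
\begin{enumerate}
\item[(a)] $\partial T=0$ in $\Cy_{1}$, $|v|\leq1$ on $\spt T$, $\pi_{\#}T=Q\cur{B_{1}}$, and the multiplicity of $T$ is at least $Q$ almost everywhere;
\item[(b)] $\|T\|(\KB_{\rho}(p))\geq\rho^{k}/\Lambda$ for $p\in\spt T$ and $0<\rho<1-|\pi(p)|$;
\item[(c)] for some constant matrix $G$ with $\Lambda^{-1}\leq G\leq\Lambda$, we have $\M_{G}(T)\leq\M_{G}(T+X)+\kappa$ for all horizontal integral $k$-cycles $X$ with compact support in $\Cy_{1}\cap\{|v|\leq2\}$.
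\end{enumerate}
\end{definition}

Regard $\ell_{G}$ as a $k$-form in $dx,df$ with constant coefficients, and put
\[
\FF_{G}(T)=\int F_{G}(\vec{T})\,d\|T\|=\M_{G}(T)-T(\ell_{G}).
\]
Since $\ell_{G}$ is exact, the inequality in (c) is equivalent to
\begin{equation}\label{almost}
\FF_{G}(T)\leq\FF_{G}(T+X)+\kappa.
\end{equation}
Since $1-\langle\vec{T},e\rangle=\frac12|\vec{T}-e|^{2}$, the identity $\pi_{\#}T=Q\cur{B_{1}}$ gives, for bounded Borel $\zeta(x)$,
\begin{equation}\label{massid}
\int\zeta\,d\|T\|=Q\int_{B_{1}}\zeta\,dx+\frac12\int\zeta\,|\vec{T}-e|^{2}d\|T\|.
\end{equation}

\begin{lemma}\label{height}
For every $\tau>0$ there is $\varepsilon(\tau,n,\Lambda)>0$ such that {\rm(a)}, {\rm(b)} and $\E(T,1)\leq\varepsilon$ imply $|v|\leq\tau$ on $\spt T\cap\Cy_{3/4}$.
\end{lemma}

\begin{proof}
Suppose $p\in\spt T\cap\Cy_{3/4}$ and $|v(p)|>\tau$. As $p$ lies in a fixed compact set, $|v|\geq\tau/2$ on $\KB_{\rho}(p)$ for some $\rho(\tau,n)<1/4$. Then $\E(T,1)\geq\tau^{2}\rho^{k}/(4\Lambda)$.
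\end{proof}

\subsection{Main regularity results}

\begin{proposition}\label{decay}
There are $\vartheta\in(0,1/4)$, $\varepsilon_{0}\in(0,1)$ and $C_{0}$, depending on $n,Q,\Lambda$, with the following property. Let $T$ be $(Q,\Lambda,\kappa)$-admissible, with
\[
\E(T,1)\leq\varepsilon^{2},\qquad\kappa\leq\varepsilon_{0}\varepsilon^{2},\qquad0<\varepsilon\leq\varepsilon_{0}.
\]
Then there is a polynomial shear $\Phi$ of size at most $C_{0}\varepsilon$ such that
\[
\E(\Phi_{\#}T,\vartheta)\leq\vartheta\varepsilon^{2},\qquad|v|\leq\vartheta^{2}\ \text{ on }\spt\Phi_{\#}T\cap\Cy_{\vartheta}.
\]
\end{proposition}

\begin{theorem}\label{epsreg}
There is $\varepsilon_{1}(n,Q,\Lambda)>0$ with the following property. Suppose that $T$ satisfies {\rm(a)} and is minimizing in $\Cy_{1}\cap\{|v|<3\}$ for a smooth metric with $\Lambda^{-1}\leq G\leq\Lambda$. If
\[
\E(T,1)+\|DG\|_{L^{\infty}}\leq\varepsilon_{1},
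\]
then $T\res\Cy_{1/2}$ is $Q$ times the graph of a smooth map, which is analytic if $G$ is.
\end{theorem}

\subsection{Proof of Proposition \ref{decay}}

We argue by blow-up. In this subsection $l$ indexes sequences, and constants depend on $n,Q,\Lambda$ unless test functions are involved.

\begin{lemma}\label{blowup}
Let $T_{l}$ be $(Q,\Lambda,\kappa_{l})$-admissible with matrices $G_{l}\rightarrow G$. Suppose that $\E(T_{l},1)\leq\varepsilon_{l}^{2}\rightarrow0$ and $\kappa_{l}/\varepsilon_{l}^{2}\rightarrow0$. Then there are a subsequence and functions $u\in W^{2,2}(B_{1})$, $w_{\ast}\in W^{1,2}(B_{1})$ such that $v_{\ast}=(Du,w_{\ast},u)$ has $\|v_{\ast}\|_{L^{2}}\leq1$, and:
\begin{enumerate}
\item for each coordinate $v^{s}$, each $q\in C(\overline{B}_{1})$ and each $r\leq3/4$,
\[
\lim_{l\rightarrow\infty}\varepsilon_{l}^{-2}\int_{\Cy_{r}}|v^{s}-\varepsilon_{l}q(x)|^{2}\,d\|T_{l}\|=Q\int_{B_{r}}|v_{\ast}^{s}-q|^{2}\,dx;
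\]
\item $(u,w_{\ast})$ solves \eqref{lineq} with $\mathcal{A}=\mathcal{A}_{G}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $l$ from $T_{l}$ and $\varepsilon_{l}$.

\emph{Step 1: averages over the fibers.} Write $dx=dx^{1}\wedge\dots\wedge dx^{k}$ and $d\hat{x}^{i}=\iota_{e_{i}}dx$. For a smooth function $g$ on $\Hn$, define $\overline{g}\in L^{1}(B_{1})$ by $Q\int\zeta\overline{g}\,dx=T(\zeta g\,dx)$ for all $\zeta\in C_{c}^{\infty}(B_{1})$. Applying $\partial T=0$ to $\zeta g\,d\hat{x}^{i}$ gives
\begin{equation}\label{bv}
Q\int\zeta_{i}\,\overline{g}\,dx=-T(\zeta\,dg\wedge d\hat{x}^{i}).
\end{equation}
Define a matrix $P_{T}$ by $(P_{T})^{s}_{i}=\langle df^{s}\wedge d\hat{x}^{i},\vec{T}\rangle$. Its entries are coordinates of $\vec{T}-e$, so $|P_{T}|\leq|\vec{T}-e|$. Since $T$ is horizontal,
\begin{equation}\label{dz}
\langle dz\wedge d\hat{x}^{i},\vec{T}\rangle=y^{i}\langle dx,\vec{T}\rangle+O(|w||\vec{T}-e|).
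\end{equation}
Thus $|\langle dv^{s}\wedge d\hat{x}^{i},\vec{T}\rangle|\leq C(|\vec{T}-e|+|v|)$ for every $s$. Use \eqref{bv} with $g=v^{s}$ and with $g=(v^{s})^{2}$. By the Cauchy--Schwarz inequality and \eqref{massid},
\[
\big\|\overline{v^{s}}\big\|_{BV(B_{1})}\leq C\varepsilon,\qquad\big\|\overline{(v^{s})^{2}}\big\|_{BV(B_{1})}\leq C\varepsilon^{2}.
\]
Along a subsequence, $\varepsilon^{-1}\overline{v^{s}}\rightarrow v_{\ast}^{s}$ and $\varepsilon^{-2}\overline{(v^{s})^{2}}\rightarrow N^{s}$ in $L^{1}(B_{1})$.

\emph{Step 2: proof of (1).} By the area formula, for almost every $x$ the slice of $T$ over $x$ consists of finitely many points $p_{\alpha}$ with integer weights $n_{\alpha}$, where
\[
|n_{\alpha}|\geq Q,\qquad\sum n_{\alpha}=Q,\qquad Q\,\overline{g}(x)=\sum n_{\alpha}g(p_{\alpha}).
\]
Moreover $\int\sum|n_{\alpha}|\,dx\leq\M(T)\leq Q|B_{1}|+\varepsilon^{2}/2$. The integrand is at least $Q$, and at least $2Q$ where the slice has more than one point. So outside a set of measure at most $\varepsilon^{2}$ the slice is a single point, and there $\overline{(v^{s})^{2}}=(\overline{v^{s}})^{2}$. It follows that $N^{s}=(v_{\ast}^{s})^{2}$, and in particular $\|v_{\ast}\|_{L^{2}}\leq1$.

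Expanding the square now proves (1) with the measure $\langle\vec{T},e\rangle\|T\|$ in place of $\|T\|$. The two measures differ by a measure of mass at most $\varepsilon^{2}/2$. By Lemma \ref{height}, $v^{s}-\varepsilon q\rightarrow0$ uniformly on $\spt T\cap\Cy_{3/4}$. This proves (1).

\emph{Step 3: the limit.} Write $v_{\ast}=(f_{\ast},u)=(y_{\ast},w_{\ast},u)$. By \eqref{bv},
\[
Q\Big|\int\zeta_{i}\overline{f^{s}}\,dx\Big|\leq\varepsilon\Big(\int\zeta^{2}d\|T\|\Big)^{1/2}.
\]
Dividing by $\varepsilon$ and using \eqref{massid}, we get $f_{\ast}\in W^{1,2}(B_{1})$. By \eqref{bv} and \eqref{dz}, $\int\zeta_{i}\overline{z}=-\int\zeta\overline{y^{i}}+O(\varepsilon^{2})$. Hence $Du=y_{\ast}$ and $u\in W^{2,2}(B_{1})$.

\emph{Step 4: proof of (2).} Fix $\eta,h\in C_{c}^{\infty}(B_{1})$ and put $P_{0}=(D^{2}\eta,Dh)$ and $F=F_{G_{l}}$. For $|t|$ small, independently of $l$, the cycle $X=(\Phi_{t\eta,th})_{\#}T-T$ is allowed in \eqref{almost}. On $\spt T$ we have $L_{\Phi_{t\eta,th}}=I+tV+O(t^{2})$, where
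\[
V(x',y',w')=\big(0,\ D^{2}\eta\,x'+\sigma(D^{2}h\,x',w)+\sigma(Dh,w'),\ Dh\,x'\big).
\]
Let $V$ act on $k$-vectors as a derivation. The area formula and Taylor expansion give
\[
\FF_{G_{l}}(T+X)=\FF_{G_{l}}(T)+tJ+O(t^{2}),\qquad J=\int DF(\vec{T})[V\vec{T}]\,d\|T\|.
\]
Taking $t=\pm\tau\varepsilon$ in \eqref{almost} gives $|J|/\varepsilon\leq C\tau+\kappa_{l}/(\tau\varepsilon^{2})$. As $\tau>0$ is arbitrary, $J/\varepsilon\rightarrow0$.

We compute this limit in a second way. We have $V\vec{T}=\widehat{P_{0}}+O(|\vec{T}-e|+|w|)$. Because $\vec{T}$ is a simple unit $k$-vector,
\[
\vec{T}=\langle\vec{T},e\rangle e+\widehat{P_{T}}+O(|\vec{T}-e|^{2}).
\]
Indeed, near $e$ it is a multiple of some $\xi(P)$, and the remaining coordinates are minors of order at least two. Lemma \ref{ellip} then gives $DF(\vec{T})=D^{2}F(e)[\widehat{P_{T}},\cdot\,]+O(|\vec{T}-e|^{2})$. Therefore
\[
J=\int\mathcal{A}_{G_{l}}(P_{T},P_{0})\,d\|T\|+O(\varepsilon^{2}).
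\]
By \eqref{bv}, $\varepsilon^{-1}\int\zeta P_{T}\,d\|T\|\rightarrow Q\int\zeta Df_{\ast}\,dx$ for $\zeta\in C_{c}^{\infty}(B_{1})$. So $J/\varepsilon\rightarrow Q\int\mathcal{A}_{G}(Df_{\ast},P_{0})\,dx$, and (2) follows.
\end{proof}

\noindent\textit{Proof of Proposition \ref{decay}.} Take any sequence as in Lemma \ref{blowup} and pass to the subsequence found there. We will find polynomial shears $\Phi_{l}$ of size at most $C_{0}\varepsilon_{l}$ such that $S_{l}=(\Phi_{l})_{\#}T_{l}$ satisfies
\begin{equation}\label{goal}
\limsup_{l\rightarrow\infty}\varepsilon_{l}^{-2}\E(S_{l},\rho)\leq C_{\ast}\rho^{2}\quad\text{for }\rho\leq\tfrac14,\qquad\sup_{\spt S_{l}\cap\Cy_{3/4}}|v|\rightarrow0,
\end{equation}
where $C_{0},C_{\ast}$ depend only on $n,Q,\Lambda$. This suffices. Indeed, fix $\vartheta<1/4$ with $C_{\ast}\vartheta\leq1/2$. If the proposition failed for $\varepsilon_{0}=1/l$ for all $l\geq2$, a subsequence of counterexamples would contradict \eqref{goal}.

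\emph{Step 1: the shear.} Let $\eta_{0}$ and $h_{0}$ be the Taylor polynomials at $0$ of $u$ and $w_{\ast}$, of degrees $2$ and $1$. By Lemma \ref{linear} their coefficients are bounded by some $C_{0}$, and on $B_{1/2}$
\[
|Du-D\eta_{0}|+|w_{\ast}-h_{0}|\leq C|x|^{2},\qquad|u-\eta_{0}|\leq C|x|^{3}.
\]
Put $\Phi_{l}=\Phi_{-\varepsilon_{l}\eta_{0},-\varepsilon_{l}h_{0}}$. Then $L_{\Phi_{l}}=I+O(\varepsilon_{l})$, and on $\spt T_{l}$
\[
v\circ\Phi_{l}=v-\varepsilon_{l}(D\eta_{0},h_{0},\eta_{0})+O(\varepsilon_{l}|v|+\varepsilon_{l}^{2}).
\]
Lemma \ref{height} gives the second part of \eqref{goal}. Lemma \ref{blowup}(1) gives, for $r\leq1/2$,
\begin{equation}\label{heights}
\lim\varepsilon_{l}^{-2}\int_{\Cy_{r}}|f|^{2}d\|S_{l}\|\leq Cr^{k+4},\qquad
\lim\varepsilon_{l}^{-2}\int_{\Cy_{r}}z^{2}d\|S_{l}\|\leq Cr^{k+6}.
\end{equation}
Since $|\vec{S}_{l}\circ\Phi_{l}-\vec{T}_{l}|\leq C\varepsilon_{l}$, the functions
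\[
I_{l}(r)=\varepsilon_{l}^{-2}\int_{\Cy_{r}}|\vec{S}_{l}-e|^{2}\,d\|S_{l}\|
\]
are uniformly bounded. Let $G_{l}'$ be the push-forward of $G_{l}$ by the constant matrix $L_{\Phi_{l}}$. For large $l$ we have $(2\Lambda)^{-1}\leq G_{l}'\leq2\Lambda$, and $S_{l}$ satisfies \eqref{almost} with $G_{l}'$ and $\kappa_{l}$ for cycles compactly supported in $\Cy_{1}\cap\{|v|\leq1\}$.

\emph{Step 2: the cutoff.} Fix $\rho\leq r<s\leq2\rho\leq1/2$. Choose $0\leq\varphi\leq1$ with $\varphi=0$ on $B_{r}$, $\varphi=1$ outside a compact subset of $B_{s}$, and $|D\varphi|^{2}+|D^{2}\varphi|\leq C(s-r)^{-2}$. By the second part of \eqref{goal}, the cycle $X=(\Psi_{\varphi})_{\#}S_{l}-S_{l}$ is allowed for large $l$.

We estimate the energy of $(\Psi_{\varphi})_{\#}S_{l}$ in three regions. Outside $\Cy_{s}$ this current equals $S_{l}$. On $\Cy_{r}$ we have $\Psi_{\varphi}(p)=(x,0)$, so there it equals $Q\cur{B_{r}\times\{0\}}$, on which $\FF_{G_{l}'}$ vanishes. On $\Cy_{s}\setminus\Cy_{r}$ write $L_{\Psi_{\varphi}}=L'+L''$, where $L'(x',y',w')=(x',\varphi^{2}y',\varphi w')$. Since $|dz|\leq C|f|$ on horizontal unit vectors,
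\[
|L''|\leq C\left(\frac{|f|}{s-r}+\frac{|z|}{(s-r)^{2}}\right).
\]
For large $l$ this is at most $1$ on $\spt S_{l}\cap\Cy_{s}$. The map $\bigwedge_{k}L'$ fixes $e$ and has norm at most one, so
\[
\big|{\textstyle\bigwedge_{k}}L_{\Psi_{\varphi}}\vec{S}_{l}-e\big|\leq|\vec{S}_{l}-e|+C|L''|.
\]
By the area formula, the energy of the image of $S_{l}\res(\Cy_{s}\setminus\Cy_{r})$ is at most the integral of $F_{G_{l}'}(\bigwedge_{k}L_{\Psi_{\varphi}}\vec{S}_{l})$ over that region. Now \eqref{almost}, Lemma \ref{ellip} and \eqref{heights} give
\[
I_{l}(r)\leq C\big(I_{l}(s)-I_{l}(r)\big)+\frac{C\rho^{k+4}}{(s-r)^{2}}+\frac{C\rho^{k+6}}{(s-r)^{4}}+o(1).
\]
Add $CI_{l}(r)$ to both sides and let $I=\limsup_{l}I_{l}$. Then
\[
I(r)\leq\frac{C}{C+1}I(s)+\frac{\rho^{k+4}}{(s-r)^{2}}+\frac{\rho^{k+6}}{(s-r)^{4}}.
\]
Lemma \ref{hole} gives $I(\rho)\leq C\rho^{k+2}$. Together with \eqref{heights}, this proves \eqref{goal}. \hfill$\square$

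\subsection{Proof of Theorem \ref{epsreg}}

If $p\in\spt T$ and $\rho\leq c(n)(1-|\pi(p)|)$, then $\KB_{2\rho}(p)$ lies in the set where $T$ is minimizing. So by Lemma \ref{density}, $T$ satisfies (b) with a constant depending on $n,\Lambda$. By Lemma \ref{height}, we may assume $|v|\leq1/16$ on $\spt T\cap\Cy_{3/4}$.

Fix $x_{0}\in B_{1/2}$ and move it to the origin by $(x,v)\mapsto(x-x_{0},v)$, which is a left translation. For a polynomial shear $\Phi$ and $r\leq1/4$ put
\[
T^{\Phi,r}=(\delta_{1/r}\circ\Phi)_{\#}(T\res\Cy_{r}).
\]

\emph{Step 1: admissibility.} We claim that there are $\tau_{0},\Lambda_{1},C_{1}$, depending on $n,Q,\Lambda$, with the following property. Suppose that $\Phi$ has size at most $\tau_{0}$, that $|v|\leq1$ on $\spt T^{\Phi,r}$, and that $\E(T^{\Phi,r},1)\leq1$. Then $T^{\Phi,r}$ is $(Q,\Lambda_{1},C_{1}\varepsilon_{1}r)$-admissible, and the Euclidean diameter satisfies
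\begin{equation}\label{diam}
\operatorname{diam}(\spt T\cap\Cy_{r})\leq C_{1}r.
\end{equation}

Choose $\tau_{0}\leq1$ so small that $|L_{\Phi}^{\pm1}|\leq2$ and that the set
\[
K=\Phi^{-1}\circ\delta_{r}\big(\Cy_{1}\cap\{|v|\leq2\}\big)
\]
lies in $\{|v|<3\}$. Condition (a) is clear. Condition (b) follows from (b) for $T$, since $\Phi$ distorts distances by at most $2$ and mass by at most $2^{k}$. The set $K$ contains $\spt T\cap\Cy_{r}$ and has diameter at most $Cr$, which gives \eqref{diam}. On $K$ the metric differs from a constant matrix $G^{0}$ by at most $C\varepsilon_{1}r$. For horizontal cycles $X$ compactly supported in $K$, minimality therefore gives
\[
\M_{G^{0}}(T\res\Cy_{r}+X)\geq(1-C\varepsilon_{1}r)\,\M_{G^{0}}(T\res\Cy_{r}).
\]
Push this forward by $\delta_{1/r}\circ\Phi$. Since $\M(T^{\Phi,r})\leq Q|B_{1}|+1$ by \eqref{massid}, we obtain (c).

\emph{Step 2: iteration.} Take $\vartheta,\varepsilon_{0},C_{0}$ from Proposition \ref{decay} for $\Lambda_{1}$. Let $\varepsilon\leq\varepsilon_{0}$ be a small number, fixed below, and require
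\[
4^{k+4}\varepsilon_{1}\leq\varepsilon^{2},\qquad C_{1}\varepsilon_{1}\leq\varepsilon_{0}\varepsilon^{2}.
\]
Put $r_{l}=\vartheta^{l}/4$. We construct polynomial shears $\Phi_{l}$ of size at most $\tau_{0}$ such that $T_{l}=T^{\Phi_{l},r_{l}}$ satisfies
\begin{equation}\label{induct}
|v|\leq1\ \text{ on }\spt T_{l},\qquad\E(T_{l},1)\leq\vartheta^{l}\varepsilon^{2}.
\end{equation}
For $l=0$ take the identity. Given $\Phi_{l}$, Step 1 shows that Proposition \ref{decay} applies to $T_{l}$, with $\vartheta^{l/2}\varepsilon$ in place of $\varepsilon$. Let $\Phi$ be the shear it provides, and put
\[
\Phi_{l+1}=\delta_{r_{l}}\circ\Phi\circ\delta_{1/r_{l}}\circ\Phi_{l}.
\]
Then $T_{l+1}=(\delta_{1/\vartheta})_{\#}\big((\Phi_{\#}T_{l})\res\Cy_{\vartheta}\big)$ satisfies \eqref{induct}. By \eqref{compose}, $\Phi_{l+1}$ is a polynomial shear whose size exceeds that of $\Phi_{l}$ by at most $C\vartheta^{l/2}\varepsilon$. Fix $\varepsilon$ so that these increments sum to at most $\tau_{0}$. This closes the induction.

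\emph{Step 3: conclusion.} Estimate \eqref{diam} now holds about every $x_{0}\in B_{1/2}$ at all scales $r_{l}$. Also $\pi(\spt T)=B_{1}$ by (a). Hence $\spt T\cap\Cy_{1/2}$, in the original coordinates, is the graph of a Lipschitz map, which we again denote by $v=(f,z)$. As $T$ is rectifiable and $\pi_{\#}T=Q\cur{B_{1}}$, the current $T\res\Cy_{1/2}$ is $Q$ times this graph.

Let $P^{(l)}$ be the matrix whose graph is $L_{\Phi_{l}}^{-1}(\R^{k})$. Since $Df$ is bounded, the tilt of $T_{l}$ at a point is at least $c|Df-P^{(l)}|$ at the corresponding point. So \eqref{induct} gives
\[
\int_{B_{r_{l}}(x_{0})\cap B_{1/2}}|Df-P^{(l)}|^{2}dx\leq Cr_{l}^{k+1}.
\]
By Campanato's criterion, $f\in C^{1,1/2}$. Horizontality gives \eqref{constraint}, so $z\in C^{1,1/2}$ too. Compactly supported contact flows produce allowed variations of $T$, so the graph is stationary. Theorem \ref{T2} finishes the proof. \hfill$\square$

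\section{Mass minimizing horizontal currents in a contact manifold}\label{sec_main}

A rectifiable current has tangent planes for Euclidean dilations. Theorem \ref{epsreg} requires flatness for $\delta_{r}$, which magnifies $z$ more strongly. The density bound closes this gap.

\begin{proof}[Proof of Theorem \ref{T3}]
(1) At $\|T\|_{g}$-almost every point of $U$ with multiplicity $Q$, the current has an isotropic approximate tangent plane in $\Xi$ with multiplicity $Q$, and its orientation is approximately continuous. These properties do not depend on the coordinates. Fix such a point and a chart adapted to it, as in Section \ref{sec_EL}. Then the Euclidean blow-ups of $\|T\|$ at $0$ converge to $Q\,\mathcal{H}^{k}\res\R^{k}$, and
\[
r^{-k}\int_{\{|p|<r\}}|\vec{T}-e|^{2}\,d\|T\|\rightarrow0 .
\]

Let $T_{r}=(\delta_{1/r})_{\#}T$, and let $K=\{|x|\leq R,\ |v|\leq R'\}$ be any box. For $r\leq1$ we have $\delta_{r}K\subset rK$, and the two dilations agree in the variables $(x,f)$. Therefore
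\begin{equation}\label{box}
\limsup_{r\rightarrow0}\|T_{r}\|(K)\leq Q|B_{R}|,\qquad\lim_{r\rightarrow0}\int_{K}\big(|\vec{T}_{r}-e|^{2}+|f|^{2}\big)\,d\|T_{r}\|=0.
\end{equation}
Choose $r_{l}\rightarrow0$ such that $\|T_{r_{l}}\|$ converges to a Radon measure $\nu$. It is supported in $\{f=0\}$. For $q\in C_{c}^{\infty}(\Hn)$, by \eqref{dz} and \eqref{box},
\[
0=T_{r_{l}}(dq\wedge d\hat{x}^{i})\rightarrow\int\partial_{x^{i}}q\,d\nu .
\]
So on $\{f=0\}$ we have $\nu=dx\otimes\mathfrak{m}(dz)$ for a measure $\mathfrak{m}$ on $\R$, and $\mathfrak{m}(\R)\leq Q$ by \eqref{box}.

Let $p$ be a limit of points of $\spt T_{r_{l}}$ along a subsequence. By Lemma \ref{density}, $\nu(\KB_{\rho}(p))\geq c\rho^{k}$ for all $\rho>0$. Thus $p=(x,0,z)$ and $\mathfrak{m}([z-\rho^{2},z+\rho^{2}])\geq c'>0$ for all $\rho$, so $z$ is an atom of mass at least $c'$. Hence only finitely many values of $z$ occur. After multiplying all $r_{l}$ by one small constant, we may assume that no value other than $0$ lies in $[-2,2]$. Then
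\[
\sup\big\{|v(p)|:p\in\spt T_{r_{l}},\ |\pi(p)|\leq1,\ |v(p)|\leq2\big\}\rightarrow0.
\]

Put $S_{l}=T_{r_{l}}\res(\Cy_{1}\cap\{|v|\leq1\})$. For large $l$ we have $\partial S_{l}=0$ in $\Cy_{1}$, and $\E(S_{l},1)\rightarrow0$ by \eqref{box} and the last display. By the constancy theorem, $\pi_{\#}S_{l}=Q_{l}\cur{B_{1}}$ for some integer $Q_{l}$. As in \eqref{massid},
\[
\M(S_{l})=Q_{l}|B_{1}|+o(1).
\]
Since $0\in\spt S_{l}$, Lemma \ref{density} bounds this mass from below, and \eqref{box} bounds it from above. So $1\leq Q_{l}\leq Q$ for large $l$. In particular almost every slice of $S_{l}$ is nonzero. Its weights are at least $Q$ in absolute value, so $\M(S_{l})\geq Q|B_{1}|$. Hence $Q_{l}=Q$ for large $l$, and $S_{l}$ satisfies (a).

Let $G_{l}=G\circ\delta_{r_{l}}$. For large $l$, the current $T_{r_{l}}$ is minimizing for $G_{l}$ in $\Cy_{1}\cap\{|v|<3\}$. So is $S_{l}$, because the masses of $S_{l}$ and $T_{r_{l}}-S_{l}$ add up to that of $T_{r_{l}}$. On this set $DG_{l}\rightarrow0$ uniformly. Theorem \ref{epsreg} applies to $S_{l}$ for large $l$, and $S_{l}$ agrees with $T_{r_{l}}$ near $0$. So $0$ is a regular point, and $T$ is analytic near it in the analytic case. By Theorem \ref{T2}, the same holds at every regular point.

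(2) The regular set is open in $\spt T$ by definition. Let $U$ be an open set meeting $\spt T$, and let $Q$ be the least multiplicity taken on a subset of $U$ of positive $\|T\|_{g}$-measure. By (1), $U$ contains a regular point.

(3) By (1) with $Q=1$, the singular set is $\|T\|_{g}$-null. By Lemma \ref{density} and the Vitali covering lemma in each chart, a $\|T\|_{g}$-null subset of $\spt T$ has zero $k$-dimensional Hausdorff measure for the Carnot--Carath\'eodory distance.
\end{proof}

\end{document}
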